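# Efficiency and revenue rankings of large pay-as-bid and uniform-price auctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We rank the pay-as-bid and uniform-price auctions in large markets with independent private values, multi-unit demand, and asymmetric bidders. With $n$ bidders, each format loses an $O(n^{-2})$ fraction of the surplus. We derive the leading constant, which is the same in every equilibrium. With symmetric multi-unit bidders, the ratio of the pay-as-bid loss to the uniform-price loss converges to a universal number, about $2.21$. With asymmetric bidders, a comparison of two variances decides which format is more efficient. We also compute the revenue difference between the formats up to a vanishing error. With symmetric bidders, the Vickrey revenue lies asymptotically halfway between them.

## 1 Introduction

Government debt, electricity, and emission permits are commonly sold by one of two auctions. In both, the highest bids win. Winners pay their own bids in the pay-as-bid auction and a common market-clearing price in the uniform-price auction. Which format is better has been debated since Friedman (1960). This paper answers the question for large markets with independent, smoothly distributed private values.

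The difficulty is that equilibria with multi-unit demand can rarely be computed. Bidders shade different units by different amounts, so both formats are inefficient (Engelbrecht-Wiggans and Kahn, 1998a,b). Ausubel et al. (2014) show that the efficiency and revenue rankings are ambiguous in general, and Baisa and Burkett (2018) find the same with one large bidder facing many small ones. Passing to the limit does not separate the formats either, since Swinkels (1999, 2001) shows that both become efficient.

We compute the first term at which the formats differ. In the uniform-price auction, the distortion of a bid is governed by the index $j$ of the unit. In the pay-as-bid auction, it is governed by $j-m_i$, where $m_i$ is the bidder's expected demand at the competitive price. The expected surplus losses are, respectively,
$$
\frac{\operatorname{Var}(j)+o(1)}{2\rho}
\qquad\text{and}\qquad
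\frac{\kappa\operatorname{Var}(j-m_i)+o(1)}{2\rho}.
$$
Here $\rho\asymp n$ is the absolute slope of expected demand, the variances are over units whose values are at the competitive price, and $\kappa$ is about $2.21$. Thus pay-as-bid is insensitive to predictable differences in bidder size and more sensitive to unpredictable ones. We obtain similar formulas for revenue. Equilibria may be mixed and asymmetric, and we assume neither monotonicity nor smoothness of strategies.

Earlier quantitative results for these formats are mostly bounds on the loss. Constant-factor guarantees are given by de Keijzer et al. (2013). Feldman et al. (2016) obtain an $O(n^{-1/2})$ relative loss for uniform-price auctions with demand uncertainty, and Hartline, Shah, and vonAllmen (2026) give robust guarantees for winner-pays-bid auctions with large supply. Such bounds cover environments that we exclude, but upper bounds alone cannot rank two formats.

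The sharpest known rates concern double auctions with a single clearing price. Rustichini, Satterthwaite, and Williams (1994) prove an $O(n^{-2})$ relative loss with unit demand. Cripps and Swinkels (2006) prove $O(n^{-2+\alpha})$, for any $\alpha>0$, with asymmetric multi-unit traders. These results rest on bids being close to values, which fails under pay-as-bid. To our knowledge, the $n^{-2}$ rate for pay-as-bid is new, as are the constants and rankings for both formats. Jackson and Kremer (2006) find first-order revenue differences when bidders' information has a common component, a force that is absent here.

Our analysis centers on the order statistic of rival bids that a unit must beat. We apply a probability integral transform and treat the index of the order statistic as a continuous variable. This device is used for iid samples by Stigler (1977) and, with high-order error terms, by Goldman and Kaplan (2017). Equilibrium bids are not iid, so we prove the expansion we need directly.

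Section 2 gives the model and the order statistic expansion. Sections 3 and 4 characterize equilibrium bidding in the two formats. Section 5 contains the rankings, and Section 6 works through an example. All proofs are in the appendix.

We write $\phi$ and $\Phi$ for the density and distribution function of a standard normal $Z$, and
$$
\lambda(z)\equiv\phi(z)/\Phi(z),\qquad \psi(z)\equiv z+\lambda(z)>0,\qquad \kappa\equiv E[\psi(Z)^4].
$$
Note that $\lambda'=-\lambda\psi$. The symbol $\tilde O(\cdot)$ hides powers of $\log n$, and $A\approx B$ means $A=B[1+\tilde O(n^{-1/2})]$. A quantity is *negligible* if it is smaller than every power of $1/n$. Positive constants $c$ and $C$ may change between lines. With $T\equiv\sqrt n\log n$, a statement holds for $s$ *near the margin* if it holds uniformly over $|s|\le MT$ for every fixed $M$.

## 2 Order statistic theory for rival bids

### 2.1 Setup

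There are $k$ identical objects and $n$ risk-neutral bidders. Bidder $i$ wants at most $d_i$ objects and privately observes her marginal values
$$
V_i\in\mathcal V_i\equiv\{v:1\ge v_1\ge\dots\ge v_{d_i}\ge0\}.
$$
We call the pair $(i,j)$ a *unit*. There are $\bar k\equiv\sum_i d_i$ units.

Each bidder submits $b_i\in\mathcal V_i$, and the $k$ highest bids win. Ties between bidders are broken by independent uniform priorities $\xi_i$, and a bidder's own units win in the order of $j$. Under pay-as-bid (PB), each winning bid is paid. Under uniform pricing (UP), each object costs the highest rejected bid.

All primitives may vary with $n$, subject to the following assumptions with fixed $d$ and $c_0>0$.

**Assumption 1.** The vectors $V_i$ are independent, and $1\le d_i\le d$. Each $V_i$ has a density on $\mathcal V_i$ with values in $[c_0,1/c_0]$ and Lipschitz constant at most $1/c_0$.

**Assumption 2.** Supply satisfies $c_0\le k/\bar k\le1-c_0$.

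**Definition 1 (equilibrium).** An equilibrium is a Bayes–Nash equilibrium in possibly mixed strategies. Under UP we also require $b_{i1}=V_{i1}$ and $b_{ij}\le V_{ij}$.

The restriction under UP is the usual one, since the excluded bids are weakly dominated. For existence, see Jackson and Swinkels (2005). Both assumptions are maintained throughout, and all remainders are uniform over equilibria.

Let $f_{ij}$ be the density of $V_{ij}$. Define expected excess supply and the competitive price $p$ by
$$
x(v)\equiv k-\sum_{i,j}P(V_{ij}>v),\qquad x(p)=0 .
$$
With $D_i\equiv\#\{j:V_{ij}>p\}$, let
$$
m_i\equiv E D_i,\quad \sigma^2\equiv\sum_i\operatorname{Var}(D_i),\quad
\rho\equiv\sum_{i,j}f_{ij}(p),\quad w_{ij}\equiv\frac{f_{ij}(p)}{\rho},\quad q_{ij}\equiv P(V_{ij}>p).
$$
The results involve the centered indices
$$
\tau^{UP}_{ij}\equiv j-\sum_{l,r}w_{lr}\,r,\qquad
\tau^{PB}_{ij}\equiv (j-m_i)-\sum_{l,r}w_{lr}(r-m_l).
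$$

The assumptions keep $p$ away from $0$ and $1$. They make the $f_{ij}$ uniformly bounded and Lipschitz, and bounded below on compact subsets of $(0,1)$. Hence $\sigma^2\asymp\rho\asymp n$, $w_{ij}\asymp1/n$, and $x'=O(n)$.

Call $X_{ij}\equiv x(V_{ij})$ the *efficient score* of a unit. For $s$ near the margin,
$$
x^{-1}(s)=p+s/\rho+\tilde O(1/n),\qquad x'(x^{-1}(s))\approx\rho,\qquad \text{density of }X_{ij}\text{ at }s\approx w_{ij}. \tag{1}
$$
Two efficient scores of the same bidder have joint density $O(n^{-2})$ there.

### 2.2 Scores and best replies

Fix an equilibrium and let $F(b)\equiv k-\sum_{i,j}P(b_{ij}>b)$. Define the *score* of a unit and the bid function $\beta$ by
$$
S_{ij}\equiv F(b_{ij}-)+\xi_i[F(b_{ij})-F(b_{ij}-)],\qquad
\beta(s)\equiv\min\{b\in[0,1]:F(b)\ge s\}.
$$
This is the randomized probability integral transform (e.g., Rüschendorf, 2009) of the pooled bid distribution. Thus $b_{ij}=\beta(S_{ij})$ almost surely, and the scores have densities $h_{ij}$ that sum to one on $[k-\bar k,k]$. The function $\beta$ is nondecreasing and left-continuous, with $\beta(k-\bar k)=0$.

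Scores of different bidders are almost surely distinct, and the $k$ highest scores win. By construction,
$$
\sum_{i,j}P(S_{ij}>s)=\sum_{i,j}P(X_{ij}>s)=k-s. \tag{2}
$$
Write $h_i\equiv\sum_jh_{ij}$, $N_i(s)\equiv\#\{j:S_{ij}>s\}$, $m_i(s)\equiv EN_i(s)$, and $N\equiv\sum_iN_i$. A subscript $-i$ removes bidder $i$ from the sum.

Unit $(i,j)$ must beat $\Gamma_{ij}$, the $(k-j+1)$th highest rival score. Its distribution function is
$$
G_{ij}(s)=P\bigl(N_{-i}(s)\le k-j\bigr).
$$
Define
$$
\pi_{ij}(v,s)\equiv
\begin{cases}
[v-\beta(s)]\,G_{ij}(s)&\text{under PB},\\[4pt]
E\bigl[(v-\beta(\Gamma_{ij}))1\{\Gamma_{ij}\le s\}\bigr]-(j-1)E\bigl[\beta(s\wedge\Gamma_{ij})-\beta(\Gamma_{i,j-1})\bigr]_+&\text{under UP},
\end{cases}
$$
where the last term is absent for $j=1$. Such unit-by-unit payoffs are standard; see Engelbrecht-Wiggans and Kahn (1998a,b).

Let $U_i(v)$ be the supremum of $\sum_j\pi_{ij}(v_j,s_j)$ over $k\ge s_1\ge\dots\ge s_{d_i}\ge k-\bar k$. A maximizer is a *best reply* of type $v$. The first lemma lets us treat bidders as choosing scores, even though they do not control their priorities.

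**Lemma 1.** Almost surely, $S_i$ is a best reply of type $V_i$, and $U_i(V_i)$ is bidder $i$'s interim payoff. Also $U_i(0)=0$. Under PB, every best reply of every type satisfies $\pi_{ij}(v_j,s_j)\ge0$ for all $j$.

### 2.3 The expansion

To first order, all units face the same competition. The next theorem also gives the term that distinguishes them.

**Theorem 2.** In either format, $\varsigma^2\equiv\operatorname{Var}N(0)\asymp n$. The following hold for $s$ near the margin, with $z=s/\varsigma$. Statements about derivatives hold almost everywhere.

(i) $G_{ij}(s)\approx\Phi(z)$, $\;1-G_{ij}(s)\approx\Phi(-z)$, and $G_{ij}'(s)\approx[1-h_i(s)]\phi(z)/\varsigma$. For $j\ge2$, $\;G_{i,j-1}(s)-G_{ij}(s)\approx\phi(z)/\varsigma$.

(ii) There is a function $\Lambda(s)\approx\lambda(z)/\varsigma$, common to all units, such that
$$
\Lambda_{ij}(s)\equiv\frac{G_{ij}'(s)}{G_{ij}(s)}
=\Lambda(s)\left[1+\frac{[j-m_i(s)]\,\psi(z)}{\varsigma}+O(h_i(s))+\tilde O(1/n)\right].
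$$

Since $(\log\lambda)'=-\psi$, part (ii) says that unit $(i,j)$ faces a common order statistic whose index is shifted by the fractional amount $j-m_i(s)$. The $j$ counts the objects the bidder needs. The $m_i(s)$ appears because she does not compete with herself.

## 3 Equilibrium bidding: pay-as-bid

We describe equilibria by comparing scores with efficient scores.

**Definition 2 (closeness and isolation).** Scores are *$R$-close* if, almost surely, for every unit and every $a$ near the margin,
$$
S_{ij}\le a\implies X_{ij}\le a+R,\qquad S_{ij}\ge a\implies X_{ij}\ge a-R .
$$
Unit $(i,j)$ is *isolated* if $|X_{ir}-X_{ij}|>\sqrt n$ for all $r\ne j$.

Closeness implies $|S_{ij}-X_{ij}|\le R$ near the margin. Given $X_{ij}$ near the margin, a unit is isolated with probability $1-O(n^{-1/2})$.

**Theorem 3.** In every pay-as-bid equilibrium, the following hold.

(i) Scores are $\tilde O(1)$-close.

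(ii) Near the margin, $\beta(s)=p-(\sigma/\rho)\lambda(s/\sigma)+\tilde O(1/n)$.

(iii) Almost surely, every isolated unit with $X_{ij}$ near the margin has
$$
S_{ij}=X_{ij}+\tau^{PB}_{ij}\,\psi(X_{ij}/\sigma)^2+\tilde O(n^{-1/4}).
$$

By part (ii), marginal units are shaded by about $(\sigma/\rho)\psi$, which is of order $n^{-1/2}$. Almost all of this shading is common and causes no misallocation. Theorem 2(ii) changes it by the proportion $(j-m_i)\psi/\sigma$. The product of these two factors explains the $\psi^2$ in part (iii).

## 4 Equilibrium bidding: uniform price

Under UP, shading is of the same order as the spacing between adjacent bids. It depends on the local density of rival bids, which is itself determined by shading. The proof must therefore exclude equilibria in which that density oscillates on the scale $1/n$.

**Theorem 4.** In every uniform-price equilibrium, scores are $O(1)$-close. Almost surely, every isolated unit with $X_{ij}$ near the margin has
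$$
S_{ij}=X_{ij}-\tau_{ij}^{UP}+o(1),\qquad b_{ij}=V_{ij}-\frac{j-1}{\rho}+o(1/n).
$$

The two formats distort in opposite directions. Uniform pricing handicaps a bidder's later units, while pay-as-bid favors them.

## 5 Ranking the formats

### 5.1 Efficiency

Let $\mathcal L$ be the expected sum of the $k$ highest values minus the expected sum of the winning values. The efficient surplus is of order $n$, so the next result gives an $O(n^{-2})$ relative loss.

**Theorem 5.** In every equilibrium,
$$
\mathcal L^{UP}=\frac1{2\rho}\Bigl[\sum_{i,j}w_{ij}(\tau^{UP}_{ij})^2+o(1)\Bigr],\qquad
\mathcal L^{PB}=\frac1{2\rho}\Bigl[\kappa\sum_{i,j}w_{ij}(\tau^{PB}_{ij})^2+o(1)\Bigr].
$$

Integration by parts gives $E[Z\lambda(Z)]=E[\lambda'(Z)]=-E[Z\lambda(Z)]-E[\lambda(Z)^2]$. Expanding the square then yields
$$
E[\psi(Z)^2]=1. \tag{3}
$$
Hence $\kappa>1$ by Jensen's inequality. Numerical integration gives about $2.21$.

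### 5.2 Revenue

Let $\mathcal R$ denote expected total revenue. The benchmark $\mathcal R^V$ is the revenue of the truthful Vickrey auction, in which each winner pays the rival values she displaces.

**Theorem 6.** In every equilibrium,
$$
\mathcal R^{UP}=\mathcal R^V+\frac1\rho\sum_{i,j}q_{ij}\tau^{UP}_{ij}+o(1),\qquad
\mathcal R^{PB}=\mathcal R^V-\frac1\rho\sum_{i,j}q_{ij}\tau^{PB}_{ij}+o(1).
$$

With symmetric bidders, the two indices coincide.

**Corollary 7.** Suppose all bidders have the same fixed value density, with $d_i=d\ge2$, and $p$ converges to $p_\infty$. Along any sequences of equilibria,
$$
\frac{\mathcal L^{PB}}{\mathcal L^{UP}}\to\kappa,\qquad
\frac{\mathcal R^{PB}+\mathcal R^{UP}}2-\mathcal R^V\to0 .
$$
If the hazard rate of the $j$th value at $p_\infty$ is strictly increasing in $j$, then $\mathcal R^{PB}>\mathcal R^V>\mathcal R^{UP}$ for large $n$. If it is strictly decreasing in $j$, the order is reversed.

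## 6 An example

Let bidder $i$'s values be the order statistics of $d_i$ independent uniform draws, and let $\theta\equiv k/\bar k$. Then $p=1-\theta$, $\rho=\bar k$, and $m_i=\theta d_i$. Under the weights $w_{ij}$, bidder $i$ is drawn with probability $d_i/\bar k$, and then $j-1$ is binomial with parameters $(d_i-1,\theta)$.

Let $\mu$ and $\nu$ be the mean and variance of $d_i-1$ under these weights. The conditional mean of $j-m_i$ is $1-\theta$ for every bidder, so Theorem 5 gives
$$
2\bar k\,\mathcal L^{UP}=\theta(1-\theta)\mu+\theta^2\nu+o(1),\qquad
2\bar k\,\mathcal L^{PB}=\kappa\,\theta(1-\theta)\mu+o(1).
$$
Pay-as-bid has the smaller leading term exactly when $\theta\nu>(\kappa-1)(1-\theta)\mu$. This never happens with equal sizes. If half of all units belong to bidders with $d_i=1$ and half to bidders with $d_i=5$, it happens once $\theta$ exceeds about $0.38$.

Theorem 6 gives $\mathcal R^{PB}=\mathcal R^V+\theta^2\mu/2+o(1)$ and $\mathcal R^{UP}=\mathcal R^V-\theta^2\mu/2+o(1)$. In this example, a seller facing similar multi-unit bidders must trade efficiency against revenue. With sufficiently unequal bidders, pay-as-bid is better on both counts.

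## 7 Conclusion

In large markets with independent private values, a few features of demand at the competitive price determine the leading differences in efficiency and revenue between the two standard formats. Equilibrium selection plays no role at this order.

The analysis uses known supply, bounded individual demand, and a joint density for each bidder's values. Aggregate uncertainty, a bidder with a nonvanishing market share, or exactly flat demand would each require a different expansion.

## Appendix: Proofs and an additional lemma

Throughout, $n$ is large. We use three simple facts.

**(F1)** By (2) and Hoeffding's inequality, $G_{ij}(-T/2)$ and $1-G_{ij}(T/2)$ are negligible.

**(F2)** By (2), for each $a$ near the margin, with positive probability some unit has $S_{ij}\ge a$ and $X_{ij}\le a+1$. Likewise, with positive probability some unit has $S_{ij}<a$ and $X_{ij}\ge a-1$.

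**(F3)** Suppose scores are $R$-close. By (1), $\int_Jh_i=O((|J|+R)/n)$ for intervals $J$ near the margin. If $R=\tilde O(1)$, then also $m_i(s)=m_i+\tilde O(n^{-1/2})$ near the margin, and $\varsigma^2=\sigma^2+\tilde O(1)$. In that case $\sigma$ may replace $\varsigma$ in Theorem 2.

### Proof of Lemma 1

Write $c_j=\beta(\Gamma_{ij})$ and $b_{d_i+1}=0$. Under UP, a bidder who bids $b$ and wins $m\ge1$ objects pays
$$
m\max\{c_m,b_{m+1}\}=\sum_{j\le m}c_j+\sum_{j\ge2}(j-1)(b_j\wedge c_j-c_{j-1})_+ .
$$
Indeed, the terms with $j\le m$ telescope to $mc_m$, the term $j=m+1$ is $m(b_{m+1}-c_m)_+$, and later terms vanish. The right side is zero if $m=0$. So in both formats, the expected payoff given $(V_i,b_i,\xi_i)$ is $\sum_j\pi_{ij}(V_{ij},S_{ij})$.

Let $\bar U_i(v)$ be the supremum of type $v$'s payoff over actual bids. Given ordered scores $s$, consider the bids $b_j=\min\{\beta(s_j)+\varepsilon,v_j\}$ for small $\varepsilon>0$.

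- If $\beta(s_j)<v_j$, the unit wins whenever score $s_j$ would, and any extra wins are profitable. It contributes at least $\pi_{ij}(v_j,s_j)-d\varepsilon$.
- If $\beta(s_j)\ge v_j$, the unit contributes $0\ge\pi_{ij}(v_j,s_j)$ under PB. Under UP, its first term takes the largest possible value $E(v_j-c_j)_+$, and the subtracted term does not increase.

Thus $\bar U_i(v)\ge\sum_j\pi_{ij}(v_j,s_j)$. Under PB we even have $\bar U_i(v)\ge\sum_j[\pi_{ij}(v_j,s_j)]_+$.

In equilibrium, the conditional mean of $\sum_j\pi_{ij}(V_{ij},S_{ij})$ given $V_i$ equals $\bar U_i(V_i)$. Hence this sum equals both $\bar U_i(V_i)$ and $U_i(V_i)$ almost surely. Both functions are continuous and $V_i$ has full support, so $U_i=\bar U_i$ on $\mathcal V_i$. The remaining claims follow. ∎

### Lemma for local probabilities

The proof is the classical exponential tilting argument; see Petrov (1975).

**Lemma 8.** Let $Y$ be a sum of at most $n$ independent variables with values in $\{0,\dots,d\}$. Suppose at least $cn$ of them take each of the values $0$ and $1$ with probability at least $c$. Let $\omega^2=\operatorname{Var}Y$, so that $\omega^2\asymp n$. For integers $m=EY+O(T)$ and $z=(m-EY)/\omega$,
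$$
P(Y=m)\approx\frac{\phi(z)}\omega,\qquad \frac{P(Y=m-1)}{P(Y=m)}=1+\frac z\omega+\tilde O(1/n).
$$
Moreover, $P(Y\le m)\approx\Phi(z)$ and $P(Y>m)\approx\Phi(-z)$.

*Proof.* Let $K(t)=\log Ee^{tY}$. For $|t|\le1$, we have $K''\asymp n$ and $K'''=O(n)$. The solution of $K'(t)=m$ therefore satisfies
$$
t=z/\omega+\tilde O(1/n),\qquad tm-K(t)=z^2/2+\tilde O(n^{-1/2}),\qquad K''(t)\approx\omega^2 .
$$
Under the tilted law $P_t(Y=y)=e^{ty-K(t)}P(Y=y)$, the summands are independent and satisfy the hypothesis with a smaller $c$. Thus the characteristic function $\chi$ of $Y-m$ under $P_t$ obeys $|\chi(u)|\le e^{-cnu^2}$ on $[-\pi,\pi]$. Combining this with a Taylor expansion of $\log\chi$ near zero gives
$$
\bigl|\chi(u)-e^{-K''(t)u^2/2}\bigr|\le Cn|u|^3e^{-cnu^2},\qquad |u|\le\pi .
$$
Fourier inversion yields $P_t(Y=m)=[2\pi K''(t)]^{-1/2}+O(1/n)$. Inserting the factor $e^{iu}-1$ yields $P_t(Y=m-1)-P_t(Y=m)=O(n^{-3/2})$. Undoing the tilt proves the first two claims.

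For the tails, sum the first claim over integers within $C_1T$ of $EY$. The Riemann sum has relative error $\tilde O(n^{-1/2})$. For large $C_1$, Hoeffding's inequality makes the omitted mass negligible relative to $\Phi(-|z|)$. ∎

### Proof of Theorem 2

*Step 1: Lemma 8 applies.* Fix $M\ge1$ and let $W=MT$. We first show that
$$
c\le\beta(W)\le1-c. \tag{4}
$$
A unit with $S_{ij}\ge W$ has $V_{ij}\ge\beta(W)$, by Lemma 1 under PB and by Definition 1 under UP. So (F2) gives $\beta(W)\le p+o(1)$.

For the lower bound, suppose a bidder raises all her scores below $W$ to $W$. This adds at most $d^2\beta(W)$ to her expected payment. If $S_{ij}<-W$, it adds at least $V_{ij}-o(1)$ to her expected value, by (F1). So (F2) gives $d^2\beta(W)\ge p-o(1)$. This proves (4).

Now consider two events for bidder $l$, each with probability at least $c$. If $V_{l1}<\beta(W)$, then $N_l(W)=0$. If $V_{l1}>[1+\beta(W)]/2$ and her other values are below $\beta(W)$, then $N_l(W)\le1\le N_l(-W)$. The last inequality holds because her first unit earns at least $c$ at score $W$, and at most a negligible amount at any score up to $-W$.

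By (2), $\sum_lP(N_l(-W)\ne N_l(W))\le2W$. Hence, for all but $O(T)$ bidders and all $|s|\le W$, the count $N_l(s)$ takes each of the values $0$ and $1$ with probability at least $c$. So Lemma 8 applies to $N(s)$, $N_{-i}(s)$, and $N_{-i,-l}(s)$. Their means are $k-s+O(1)$, and their variances are $\varsigma^2+O(T)$.

*Step 2: the expansion.* For any integer-valued $Y$ independent of $N_l$,
$$
P(N_l+Y\le m)=P(Y\le m)-\sum_rP(N_l\ge r)\,P(Y=m-r+1). \tag{5}
$$
Since $P(N_l(s)\ge r)=P(S_{lr}>s)$, the function $G_{ij}$ is Lipschitz, with
$$
G_{ij}'(s)=\sum_{l\ne i}\sum_rh_{lr}(s)\,P\bigl(N_{-i,-l}(s)=k-j-r+1\bigr). \tag{6}
$$
Also $G_{i,j-1}-G_{ij}=P(N_{-i}=k-j+1)$. Part (i) now follows from Lemma 8.

For part (ii), let $g=P(N(s)=k)$, $\Psi=P(N(s)\le k)$, and $t=z/\varsigma$. Condition $g$ on $N_i+N_l$ and use the ratio in Lemma 8. For bounded integers $a$, this gives
$$
P(N_{-i,-l}=k-a)=g\bigl[1+(a-m_i(s)-m_l(s))t+\tilde O(1/n)\bigr].
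$$
Let $\eta=\sum_{l,r}h_{lr}(s)[r-1-m_l(s)]$, which is bounded. Substituting into (6),
$$
G'_{ij}=g(1+\eta t)\bigl[1+(j-m_i(s))t+O(h_i)+\tilde O(1/n)\bigr].
$$
Next, condition $\Psi$ on $N_i$ to obtain $\Psi-G_{ij}=g[j-m_i(s)+\tilde O(n^{-1/2})]$. Since $g/\Psi\approx\lambda(z)/\varsigma$,
$$
G_{ij}=\Psi\bigl[1-(j-m_i(s))\lambda(z)/\varsigma+\tilde O(1/n)\bigr].
$$
Dividing the last two displays proves (ii) with $\Lambda=g(1+\eta t)/\Psi$. ∎

### Proof of Theorem 3

Best replies exist for all types because $\beta$ is lower semicontinuous. Call $(i,j,v,s)$ a *placement* if $v$ and $s$ are the $j$th coordinates of some type of bidder $i$ and of one of its best replies. We prove the theorem for all placements, with $x(v)$ and $s$ in place of $X_{ij}$ and $S_{ij}$. Fix $M\ge1$ and let $W=(M+1)T$.

*Step 1: comparison with single-unit problems.* On $[-W,k]$, let $\Lambda_i^-=\min_j\Lambda_{ij}$ and $\Lambda_i^+=\max_j\Lambda_{ij}$. Below $-W$, set $\Lambda_i^-=0$. For a placement $(i,j,v,s)$, consider the objectives
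$$
[v-\beta(y)]\exp\int_{-W}^y\Lambda_i^\pm .
$$
Let $y^-$ be the smallest maximizer of the minus version over $[k-\bar k,k]$. Let $y^+$ be the largest maximizer of the plus version over $[-W,k]$. We claim that
$$
y^-\le s\le y^+. \tag{7}
$$

Suppose $s<y^-$. The minus objective equals $v\ge0$ at the lowest score and is nonincreasing up to $-W$. Hence $y^->-W$ and $v>\beta(y^-)$. Raise to $y^-$ every score $s_r<y^-$ with $r\le j$. This preserves the order of the scores. Each raised unit has $v_r\ge v$, so the definition of $y^-$ gives
$$
v_r-\beta(s_r)<[v_r-\beta(y^-)]\exp\int_{s_r}^{y^-}\Lambda_i^- .
$$
Also $G_{ir}(s_r)\exp\int_{s_r}^{y^-}\Lambda_i^-\le G_{ir}(y^-)$, and the new payoff is positive. So each raised unit strictly gains, a contradiction.

Suppose $s>y^+$. Lower to $y^+$ every score $s_r>y^+$ with $r\ge j$. Each lowered unit has $\beta(s_r)\le v_r\le v$ by Lemma 1, so
$$
[v_r-\beta(s_r)]\frac{G_{ir}(s_r)}{G_{ir}(y^+)}\le[v_r-\beta(s_r)]\exp\int_{y^+}^{s_r}\Lambda_i^+<v_r-\beta(y^+).
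$$
Again each moved unit strictly gains. This proves (7).

*Step 2: a lower bound on bids.* By Theorem 2 and $\int h_i\le d$, we have $\int_{-W}^{-MT}\Lambda_i^-\ge c(\log n)^2$. Comparing $y^-$ with $-MT$ shows that
$$
y^-<-W\implies v\le\beta(-MT)+\text{negligible}. \tag{8}
$$
By (F2), some placement has $s<-W$ and $x(v)\ge-W-1$. So (7) and (8) give
$$
\beta(-MT)\ge p-O(T/n). \tag{9}
$$

*Step 3: closeness.* Let $[a,a+\Delta]\subset[-MT,MT]$. Assume either that $\Delta=\sqrt n$, or that $\Delta=1$ and $\max_i\int_{-W}^Wh_i=\tilde O(n^{-1/2})$. Take placements $(i,j,v,s)$ and $(l,r,v',s')$ with $s'\le a$, $s\ge a+\Delta$, and $x(v)\le W$. We claim that
$$
v'-v\le\tilde O(1/n). \tag{10}
$$

Let $y^+$ belong to the first placement and $y^-$ to the second. By (7), $y^-\le a$ and $y^+\ge a+\Delta$. If $y^-<-W$, then (10) follows from (8) and $v\ge\beta(s)$.

Otherwise, put
$$
I^+=\int_{y^-}^{y^+}\Lambda_i^+,\qquad I^-=\int_{y^-}^{y^+}\Lambda_l^-,\qquad A=v-\beta(y^+).
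$$
The plus objective is nonnegative at $s$, so $A\ge0$. By (9), $A=O(T/n)$. The two maximizers satisfy
$$
v'-\beta(y^-)\ge[v'-\beta(y^+)]e^{I^-},\qquad v-\beta(y^-)\le Ae^{I^+}.
$$
Subtracting gives, provided $I^->0$,
$$
v'-v\le A\,\frac{e^{I^+-I^-}-1}{1-e^{-I^-}}. \tag{11}
$$
It therefore suffices to show that
$$
|I^\pm-I|\le\tilde O(n^{-1/2})\min\{I,1\},\qquad\text{where } I\equiv\int_{y^-}^{y^+\wedge W}\Lambda>0 .
$$
There are three sources of error.

- The terms in Theorem 2(ii) other than $O(h_i)$ contribute $\tilde O(n^{-1/2})I$, and $I=\tilde O(1)$.
- For the $O(h_i)$ term, let $L=\sqrt n/\log n$ and $\bar\Lambda=\lambda(y^-/\varsigma)/\varsigma\le C/L$. The function $\lambda$ is decreasing, and its logarithmic derivative is $O(\log n)$ in this range. Hence $\Lambda\le C\bar\Lambda$ on $[y^-,W]$, and $\min\{I,1\}\ge c\bar\Lambda\min\{y^+-y^-,L\}$. The error relative to $\min\{I,1\}$ is thus at most $C\int_{-W}^Wh_i/\min\{\Delta,L\}$, which is $\tilde O(n^{-1/2})$ in both cases. The same holds for $h_l$.
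- If $y^+>W$, the integrals beyond $W$ are at most sums of $d$ terms of the form $-\log G_{ij}(W)$. They are $O(\Phi(-W/\varsigma))$, which is negligible relative to $\min\{I,1\}\ge c\,\Phi(-MT/\varsigma)$.

This proves (10). Now apply it with one of the two placements supplied by (F2). Every placement with $s'\le a$ has $x(v')\le a+\Delta+\tilde O(1)$. Every placement with $s\ge a+\Delta$ has $x(v)\ge a-\tilde O(1)$.

Since $M$ is arbitrary, the case $\Delta=\sqrt n$ shows that scores are $2\sqrt n$-close. Then (F3) gives $\int_{-W}^Wh_i=O(T/n)$, so the case $\Delta=1$ applies. This proves part (i).

*Step 4: the bid function.* Let $\Pi(v)=U_1(v,0,\dots,0)$, and let $s(v)$ be the first score in a best reply of this type. The function $\Pi$ is convex, with $\Pi(0)=0$ and subgradient $G_{11}(s(v))$.

Let $|x(v)|\le MT$ and $z=x(v)/\sigma$. By part (i), Theorem 2, and (1),
$$
\Pi(v)=\int_0^vG_{11}(s(u))\,du\approx\frac\sigma\rho\int_{-\infty}^z\Phi=\frac\sigma\rho\,\Phi(z)\psi(z).
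$$
Here the range $x(u)<-W$ contributes $O(\Phi(-W/\sigma))$. This is negligible relative to the right side, because $\psi(z)\ge c/\log n$.

Units of value zero contribute nothing to a best reply, by Lemma 1. Hence $\Pi(v)=[v-\beta(s(v))]G_{11}(s(v))$, and so
$$
v-\beta(s(v))=(\sigma/\rho)\psi(z)+\tilde O(1/n).
$$
By (1), part (ii) holds at the points $s(v)=x(v)+\tilde O(1)$. It extends to all $s$ near the margin because $\beta$ is monotone and $\lambda$ is Lipschitz.

*Step 5: the exact shift.* By part (i), the score of an isolated unit near the margin can be moved by up to $\sqrt n/2$ without violating the order constraints.

Take isolated placements $(i,j,v,s)$ and $(l,r,v',s')$ whose scores lie within $\tilde O(1)$ of a point $a$ near the margin, with $s-s'\ge n^{-1/4}$. Neither gains by moving to the other's score. So (11) holds with
$$
A=v-\beta(s),\qquad I^+=\int_{s'}^s\Lambda_{ij},\qquad I^-=\int_{s'}^s\Lambda_{lr}.
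$$
Write $\psi_a=\psi(a/\sigma)$ and $I=\int_{s'}^s\Lambda=\tilde O(n^{-1/2})$. By (F3), the averages of $h_i$ and $h_l$ over $[s',s]$ are $\tilde O(n^{-3/4})$. Theorem 2 then gives $I^-\approx I$ and
$$
I^+-I^-=I\bigl[(\tau_{ij}^{PB}-\tau_{lr}^{PB})\psi_a/\sigma+\tilde O(n^{-3/4})\bigr].
$$
By parts (i) and (ii), $A=(\sigma/\rho)\psi_a+\tilde O(1/n)$. Thus (11) becomes
$$
x(v')+\tau^{PB}_{lr}\psi_a^2\le x(v)+\tau^{PB}_{ij}\psi_a^2+\tilde O(n^{-1/4}). \tag{12}
$$

Now fix the primed placement and set $a=s'+n^{-1/4}$. The expected number of units with $S_{ij}>a$ is $k-a$. By (1), (2), and $\sum w_{ij}\tau^{PB}_{ij}=0$, the expected number with $X_{ij}+\tau_{ij}^{PB}\psi_a^2>a+n^{-1/4}$ is $k-a-n^{-1/4}+\tilde O(n^{-1/2})$. Hence the units with
$$
S_{ij}>a\quad\text{and}\quad X_{ij}+\tau_{ij}^{PB}\psi_a^2\le a+n^{-1/4}
$$
have expected number at least $n^{-1/4}/2$.

For all such units, both $X_{ij}$ and $S_{ij}$ are $a+\tilde O(1)$. The non-isolated ones have expected number $\tilde O(n^{-1/2})$, so an isolated one occurs with positive probability. Using it in (12) gives
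$$
x(v')+\tau_{lr}^{PB}\psi_a^2\le s'+\tilde O(n^{-1/4}).
$$
For the reverse inequality, fix the unprimed placement, set $a=s-n^{-1/4}$, and count the units with $S_{ij}\le a$ and $X_{ij}+\tau^{PB}_{ij}\psi_a^2>a-n^{-1/4}$ in the same way. Replacing $a$ by the efficient score changes $\psi_a^2$ by $\tilde O(n^{-1/2})$. This proves part (iii). ∎

### Proof of Theorem 4

*Step 1: closeness.* Fix $M\ge1$ and let $W=(M+1)T$. First bids are truthful, so for $s<s'$,
$$
\sum_lP\bigl(\beta(s)<V_{l1}<\beta(s')\bigr)\le s'-s .
$$
With $s'=W$ and (4), this keeps $\beta$ away from $0$ and $1$ on $[-W,W]$. It then makes $\beta$ Lipschitz there, with $\beta'\le C_2/n$.

Write $g(s)=\phi(s/\varsigma)/\varsigma$. By Theorem 2, almost everywhere on $[-W,W]$,
$$
\begin{aligned}
\partial_s\pi_{ij}(v,s)&=(v-\beta)G'_{ij}-(j-1)(G_{i,j-1}-G_{ij})\beta'\\
&=g\bigl[(1+e_1)(v-\beta)(1-h_i)-(1+e_2)(j-1)\beta'\bigr],
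\end{aligned} \tag{13}
$$
where $e_1$ and $e_2$ are $\tilde O(n^{-1/2})$.

Let $|a|\le MT$, $a'=a+8d$, and $J(y)=\int_{-W}^yg\,(1/2-h_i)$. The function $g$ changes by a factor of at most two on intervals of length $8d$, and $\int h_i\le d$. Therefore
$$
J(a')-J(s)\ge d\max_{[s,a']}g\ge g(a)\qquad\text{for all }s\in[-W,a].
$$
So the smallest maximizer $y^*$ of $J$ on $[-W,a']$ exceeds $a$, and $J(y^*)\ge g(a)$.

Suppose $v\ge\beta(a')+8dC_2/n$. Then (13) gives $\partial_s\pi_{ir}(v,s)\ge(4dC_2/n)J'(s)$ on $[-W,a']$, for every $r$. Hence $y^*$ is strictly better than each score in $[-W,y^*)$. It is also strictly better than each $s<-W$, since
$$
\pi_{ir}(v,s)-\pi_{ir}(v,-W)\le d\,G_{i1}(-W),
$$
which is negligible relative to $g(a)/n$.

It follows that $S_{ij}\le a$ implies $V_{ij}\le\beta(a)+O(1/n)$. Otherwise the bidder would gain by raising to $y^*$ all scores $S_{ir}<y^*$ with $r\le j$. In the other direction, $S_{ij}\ge a$ implies $V_{ij}\ge\beta(a)$. By (F2), $x(\beta(a))=a+O(1)$, and scores are $O(1)$-close.

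*Step 2: a limit problem.* Take any sequence of equilibria and any points $a_n=O(T)$. Let
$$
B_n(u)=x(\beta(a_n+u))-a_n .
$$
On $|u|\le T$, these functions are nondecreasing and uniformly Lipschitz, and $B_n(u)-u$ is uniformly bounded. Pass to a subsequence along which $B_n\to B$ locally uniformly and $\sum_iw_{ij}\to w_j$ for each $j$. Note that $w_1>0$. Define
$$
H_j(u)=\int_0^uB+(j-1)B(u),
$$
and let $\hat H_j$ be its greatest convex minorant. Both functions grow quadratically.

Consider isolated $j$th units with $X_{ij}-a_n\to y$ and $S_{ij}-a_n\to u$. By (1), (13), and (F3), locally uniformly in $t$,
$$
\frac{\rho}{g(a_n)}\bigl[\pi_{ij}(V_{ij},a_n+t)-\pi_{ij}(V_{ij},a_n)\bigr]\to yt-H_j(t)+H_j(0).
$$
The order constraints do not restrict bounded moves of an isolated unit. Hence
$$
u\text{ maximizes }yt-H_j(t)\text{ over }t\in\mathbb R,\qquad\text{so }y\in\partial\hat H_j(u). \tag{14}
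$$

Fix $u$ at which every $\hat H_j$ is differentiable, and fix $\varepsilon>0$. By (14), closeness, and compactness, the following holds for large $n$. An isolated $j$th unit has $S_{ij}>a_n+u$ if $X_{ij}-a_n\ge\hat H_j'(u)+\varepsilon$, and $S_{ij}<a_n+u$ if $X_{ij}-a_n\le\hat H_j'(u)-\varepsilon$. Non-isolated units with $X_{ij}-a_n$ bounded have vanishing expected number. Therefore
$$
\sum_i\bigl[P(S_{ij}>a_n+u)-P(X_{ij}>a_n+u)\bigr]\to w_j[u-\hat H_j'(u)].
$$
Summing over $j$ and using (2),
$$
\sum_jw_j\hat H_j'(u)=u\quad\text{for almost every }u. \tag{15}
$$

*Step 3: every $H_j$ is convex.* The function $H_1$ is convex because $B$ is nondecreasing. Suppose $j\ge2$ is the first index for which $H_j$ is not convex. Let $(u_0,u_1)$ be a component of $\{H_j>\hat H_j\}$. The minorant is affine on this interval, so the interval is bounded and $H_j$ lies strictly above its chord there.

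For $r\ge j$, let $\gamma=(j-1)/(r-1)$. Then $H_j=\gamma H_r+(1-\gamma)H_1$, so $\gamma\hat H_r+(1-\gamma)H_1$ is a convex minorant of $H_j$. Thus
$$
H_j-\hat H_j\le\gamma(H_r-\hat H_r).
$$
It follows that every $\hat H_r$ with $r\ge j$ is affine on $(u_0,u_1)$.

Put $\bar w=\sum_{r<j}w_r$, $\alpha=\sum_{r<j}w_r(r-1)/\bar w$, and $D(u)=u/\bar w-B(u)$. Since $\hat H_r=H_r$ for $r<j$, equation (15) reads
$$
D+\alpha D'=K,\qquad K\equiv\Bigl(\alpha+\sum_{r\ge j}w_r\hat H_r'\Bigr)\Big/\bar w .
$$
The function $K$ is nondecreasing on $\mathbb R$ and constant on $(u_0,u_1)$.

If $\alpha=0$, then $D$ is constant on that interval. If $\alpha>0$, then because $D$ grows at most linearly,
$$
D(u)=\int_0^\infty K(u-\alpha t)e^{-t}\,dt .
$$
So $D$ is nondecreasing, and $D'=(K-D)/\alpha$ is nonincreasing on $(u_0,u_1)$. In either case $D$ is concave on this interval. Then $B$, and hence $H_j$, is convex on it. This contradicts $H_j$ lying above its chord.

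*Step 4: conclusion.* Equation (15) is now $B+\alpha B'=u$, with $\alpha=\sum_jw_j(j-1)$. The only solution with $B(u)-u$ bounded is $B(u)=u-\alpha$. The maximizer in (14) is therefore $u=y-(j-1-\alpha)$, at which $B(u)=y-(j-1)$.

Given any sequence of isolated units near the margin, apply this with $a_n=X_{ij}$ and $y=0$. Every subsequence has a further subsequence along which both stated expansions hold. This proves that they hold uniformly. ∎

### Proof of Theorem 5

Let $\delta_{ij}(s)=-\tau_{ij}^{UP}$ under UP, and $\delta_{ij}(s)=\tau^{PB}_{ij}\psi(s/\sigma)^2$ under PB. By Theorems 3 and 4, there are $1\le R=\tilde O(1)$ and $\varepsilon_n$, with $R\varepsilon_n\to0$, such that the following hold on $[-3T,3T]$. Scores are $R$-close, $|\delta_{ij}|\le R$, and isolated units satisfy
$$
|S_{ij}-X_{ij}-\delta_{ij}(X_{ij})|\le\varepsilon_n. \tag{16}
$$

*Step 1: an exact identity.* Denote units by $e,e',e''$, and write $e'\succ e$ if the auction ranks $e'$ above $e$. List the units by decreasing value, and then sort the list into the order $\succ$ by insertion.

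Each pair with $V_e>V_{e'}$ and $e'\succ e$ is swapped exactly once. At that moment, the number of units above the pair is
$$
Y_{ee'}\equiv\#\{e'':V_{e''}>V_{e'},\ e''\succ e\}.
$$
The swap changes the first $k$ entries only if $Y_{ee'}=k-1$. Units of the same bidder are never swapped. Summing over ordered pairs of units of different bidders,
$$
\mathcal L=\sum_{e,e'}E\bigl[(V_e-V_{e'})_+\,1\{S_e<S_{e'}\}\,1\{Y_{ee'}=k-1\}\bigr]. \tag{17}
$$

*Step 2: the probability that a swap matters.* Condition on the values and scores of the two bidders concerned, and suppose $V_e>V_{e'}$ and $S_e<S_{e'}$.

If $X_e>T$, closeness gives $Y_{ee'}\le N(T-R)$. If $X_e<-T$, then $Y_{ee'}$ counts every unit with efficient score above $-T+2R$. In both cases, Hoeffding's inequality makes the conditional probability of $Y_{ee'}=k-1$ negligible.

If $|X_e|\le T$, then $0<X_e-X_{e'}\le2R$. The other bidders make independent contributions to $Y_{ee'}$. Except with probability $O(R/n)$, each contributes her number of efficient scores above $X_e$. So their sum has mean $k-X_e+O(R)$ and variance $\sigma^2+O(T)$, and it satisfies the hypothesis of Lemma 8. The conditional probability of $Y_{ee'}=k-1$ is therefore $\approx\phi(X_e/\sigma)/\sigma$.

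*Step 3: integration.* By (1), $\rho(V_e-V_{e'})\approx X_e-X_{e'}$, and the joint density of $(X_e,X_{e'})$ is $\approx w_ew_{e'}$. Pairs containing a non-isolated unit contribute $O(R^2n^{-1/2})$ to $\rho\mathcal L$.

For isolated pairs, (16) shows that the event $S_e<S_{e'}$ is the event
$$
X_e-X_{e'}<\delta_{e'}(X_e)-\delta_e(X_e),
$$
up to a change of $2\varepsilon_n+\tilde O(n^{-1/2})$ in the threshold. Integrating (17) over $X_e-X_{e'}$ gives
$$
\rho\mathcal L=\frac12\int_{-T}^{T}\frac{\phi(s/\sigma)}\sigma\sum_{e,e'}w_ew_{e'}\,[\delta_{e'}(s)-\delta_e(s)]_+^2\,ds+o(1).
$$
Adding the pairs from the same bidder changes the sum by $O(R^2/n)$. Since $\sum_ew_e\delta_e=0$, the full double sum equals $\sum_ew_e\delta_e(s)^2$. Hence
$$
2\rho\mathcal L=\sum_ew_eE[\delta_e(\sigma Z)^2]+o(1),
$$
which gives both formulas. ∎

### Proof of Theorem 6

We keep the notation of the previous proof. Let $G^0_{ij}$ be defined like $G_{ij}$, with efficient scores in place of scores. The interim Vickrey payoff is
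$$
U_i^V(v)=\sum_j\int_0^{v_j}G^0_{ij}(x(u))\,du .
$$

*Step 1: rivals' distortions cancel.* Fix $|s|\le T$. The differences $\zeta_{lr}=P(S_{lr}>s)-P(X_{lr}>s)$ are $O(R/n)$, and they sum to zero by (2).

Interpolate linearly between the law of each $N_l(s)$ and the law of its efficient counterpart. By (5) and Lemma 8, the derivative of the winning probability along this path has absolute value
$$
\frac{\phi(s/\sigma)}\sigma\Bigl|\sum_{l\ne i}\sum_r\zeta_{lr}\bigl[1+\tilde O(n^{-1/2})\bigr]\Bigr|=\tilde O(1/n).
$$
Thus $G_{ij}(s)=G^0_{ij}(s)+\tilde O(1/n)$.

*Step 2: interim payoffs.* The function $\Delta_i=U_i-U_i^V$ is Lipschitz, with $\Delta_i(0)=0$. Since $U_i$ is convex and $S_i$ is a best reply, almost surely
$$
\partial_j\Delta_i(V_i)=G_{ij}(S_{ij})-G^0_{ij}(X_{ij}).
$$
If $|X_{ij}|>T$, this is negligible by closeness and Hoeffding's inequality. If $|X_{ij}|\le T$, it is $\tilde O(n^{-1/2})$ by Step 1 and Theorem 2. If the unit is also isolated, then by (16) and (F3) it equals
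$$
\frac{\phi(X_{ij}/\sigma)}\sigma\bigl[\delta_{ij}(X_{ij})+o(1)\bigr]+\tilde O(1/n).
$$
These estimates hold almost everywhere in $\mathcal V_i$. By Fubini's theorem and continuity of $\Delta_i$, they may be integrated along segments in $\mathcal V_i$ parallel to the $j$th axis.

Travel from $0$ to $v$ by raising the first coordinate, then the second, and so on. This gives $\Delta_i(v)=\tilde O(1/n)$ for every $v$. If no coordinate of $v$ has $|x(v_j)|\le2T$, the moving unit is isolated whenever its efficient score is in $[-T,T]$. In that case, by (1),
$$
\Delta_i(v)=\frac1\rho\sum_j1\{v_j>p\}\,E[\delta_{ij}(\sigma Z)]+o(1/n).
$$
The excluded types have probability $O(T/n)$, so
$$
E\Delta_i(V_i)=\frac1\rho\sum_jq_{ij}E[\delta_{ij}(\sigma Z)]+o(1/n).
$$

*Step 3: revenue.* Revenue is surplus minus the bidders' payoffs. Hence
$$
\mathcal R-\mathcal R^V=-\mathcal L-\sum_iE\Delta_i(V_i).
$$
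Theorem 5 gives $\mathcal L=O(1/n)$. Finally, $E[\delta_{ij}(\sigma Z)]$ equals $-\tau^{UP}_{ij}$ under UP, and it equals $\tau_{ij}^{PB}$ under PB by (3). ∎

### Proof of Corollary 7

Symmetry gives $\tau^{PB}_{ij}=\tau^{UP}_{ij}$. Their variance is bounded away from zero because $d\ge2$ and each $f_{ij}(p)\ge c$. The two limits follow from Theorems 5 and 6.

The quantity $\rho^{-1}\sum_{i,j}q_{ij}\tau^{UP}_{ij}$ is $k/\rho$ times a difference of two means of $j$. The first mean uses the weights $q_{ij}/k$, and the second uses $w_{ij}$. The ratio of the second weights to the first is proportional to the hazard rate $f_{ij}(p)/q_{ij}$. So the limit of the difference is negative if the hazard rate at $p_\infty$ is strictly increasing in $j$, and positive if it is strictly decreasing. Theorem 6 then gives the stated orders. ∎
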